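\documentclass{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amsthm,amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{reminder}[theorem]{Reminder}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Homeo}{Homeo}

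\begin{document}

\title[Milnor-Wood inequality for bounded cohomology classes]
{Milnor-Wood inequality for bounded cohomology classes on klt varieties of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{32Q20, 53C23, 20J06, 14E30, 58J35}

\begin{abstract}
We show that a Milnor-Wood inequality holds on varieties of general type without any linearity assumption. If $X$ is a projective klt variety of dimension $d$ with big and nef canonical divisor, then every degree two bounded cohomology class $\kappa$ of the fundamental group of its smooth locus satisfies $|\kappa\cdot K_X^{d-1}|\leq 4\|\kappa\|\,K_X^d/d$. Ball quotients show that the factor $4$ is optimal and that $d$ cannot be replaced by anything larger than $d+1$. The result covers all actions on the circle by orientation preserving homeomorphisms and all representations into Hermitian Lie groups of any rank. It comes from a form of Gromov's smoothing inequality in degree two with the best dimension-free constant.
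\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Milnor \cite{Mil58} bounded the Euler number of a flat plane bundle over a closed surface in terms of the genus. Wood \cite{Woo71} found that linearity is not needed for such a bound, since there is one for flat circle bundles with structure group $\Homeo^+(S^1)$. Gromov \cite{Gro82} explained both results at once: the Euler class is bounded, and on a surface of genus $g\geq 1$ every bounded class $\kappa$ has degree at most $(4g-4)\|\kappa\|$. The same argument applies to the Toledo invariant of a representation into a Hermitian Lie group $G$, by \cite{DT87} and \cite{CO03}.

In higher dimension, Milnor-Wood inequalities were first studied for ball quotients, see \cite{BI07} and \cite{KM17}. Koziarz and Maubon \cite{KM10} observed that the base need not be locally symmetric. For smooth varieties $X$ of general type of dimension $d$, and for the classical groups $G$ of rank at most two except $\mathrm{SO}^*(10)$, they proved that the Toledo invariant satisfies
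\begin{equation}\label{eq:KM}
|\tau(\rho)|\leq \rk(G)\cdot\frac{K_{X_\can}^d}{d+1}.
\end{equation}
Costantini and Greb \cite{CG23} extended this to klt varieties and to fundamental groups of their smooth loci, and they expect the condition on the rank to be unnecessary. For variations of Hodge structure of weight one there are related inequalities in every rank, see \cite{VZ07}, \cite{CGT26} and \cite{Xu26}. These results on varieties of general type all rest on the semistability of a Higgs bundle, so they are confined to linear representations. In this paper we carry out the step of Wood and Gromov on such varieties, and prove an inequality whose only hypothesis on the class is that it is bounded.

Let us define the invariant to be estimated. Let $X$ be a complex projective klt variety of dimension $d\geq2$ with $K_X$ big and nef. For $m$ sufficiently large and divisible, $d-1$ general members of $|mK_X|$ meet in a smooth curve $C$ inside the regular locus $X_\reg$, and we set
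\[K_X^{d-1}:=m^{1-d}[C]\in H_2(X_\reg,\bR).\]
A bounded class $\kappa\in H^2_b(\pi_1(X_\reg),\bR)$ has a Gromov norm $\|\kappa\|$ and an image in $H^2(X_\reg,\bR)$. We write $\kappa\cdot K_X^{d-1}$ for the value of this image on $K_X^{d-1}$. Suppose for example that $\rho\colon\pi_1(X_\reg)\to G$ is a representation into a connected Hermitian Lie group with finite center, whose symmetric space is normalized to have minimal holomorphic sectional curvature $-1$. If $4\pi\kappa$ is the pull-back of the bounded K\"ahler class, then $\kappa\cdot K_X^{d-1}$ is the Toledo invariant $\tau(\rho)$ of \cite{KM10} and \cite{CG23}.

We can now state the main theorem.

\begin{theorem}\label{thm:intro}
Let $X$ be a projective klt variety of dimension $d\geq 2$ with big and nef canonical divisor. Then every class $\kappa\in H^2_b(\pi_1(X_\reg),\bR)$ satisfies
\[|\kappa\cdot K_X^{d-1}|\leq 4\|\kappa\|\cdot\frac{K_X^d}{d}.\]

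The smallest number $C_d$ that can replace $4/d$ in dimension $d$ satisfies
\[\frac4{d+1}\leq C_d\leq\frac4d.\]
In particular, $4$ is the best factor that is independent of the dimension.
\end{theorem}

Here are three consequences. The first is Wood's inequality over a base of arbitrary dimension.

\begin{cor}\label{cor:intro}
Let $X$ be as in Theorem~\ref{thm:intro}.
\begin{enumerate}
\item The Euler class of any homomorphism $\rho\colon\pi_1(X_\reg)\to\Homeo^+(S^1)$ satisfies
\[|e(\rho)\cdot K_X^{d-1}|\leq 2\cdot\frac{K_X^d}{d}.\]
\item Any representation $\rho$ of $\pi_1(X_\reg)$ into a connected Hermitian Lie group $G$ with finite center, classical or exceptional and of any rank, satisfies
\[|\tau(\rho)|\leq\rk(G)\cdot\frac{K_X^d}{d}.\]
\item For every $\ep>0$, some positive multiple $nK_X^{d-1}$ is represented by a continuous map $\Sigma\to X_\reg$ from a closed oriented surface without spherical components such that
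\[|\chi(\Sigma)|\leq\Bigl(\frac2d+\ep\Bigr)\,nK_X^d.\]
\end{enumerate}
\end{cor}

The surfaces in (3) are much more efficient than the algebraic curves defining the class, for which adjunction gives the factor $1+m(d-1)$ in place of $2/d$.

Theorem~\ref{thm:intro} is a consequence of an estimate in Riemannian geometry. At any point of a Riemannian manifold, a $2$-form can be written as $\sigma=\sum_i a_i\,e^{2i-1}\wedge e^{2i}$ in a suitable orthonormal coframe. Its \emph{comass} is $\max_i|a_i|$ and its \emph{mass} is $\mass(\sigma):=\sum_i|a_i|$.

\begin{theorem}\label{thm:riem}
Let $(M,g)$ be a closed connected Riemannian manifold with $\Ric\geq-\lambda g$, where $\lambda>0$, and let $\kappa\in H^2_b(\pi_1(M),\bR)$. Then
\[\inf_\sigma\ \frac1{\vol(M)}\int_M\mass(\sigma)\leq\frac2\pi\,\lambda\,\|\kappa\|,\]
where $\sigma$ runs over the closed $2$-forms representing the image of $\kappa$ in $H^2(M,\bR)$. No constant smaller than $2/\pi$ works in all dimensions.
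\end{theorem}

The closest earlier result is Gromov's smoothing inequality \cite{Gro82}, together with its refinements in \cite{BCG91}, \cite{CoW18} and \cite{CaW22}. These control the comass of a representative. The degree of a $2$-form on a K\"ahler manifold is a trace, so passing from a comass bound to a degree bound costs a factor $d$. This is precisely the factor that has to be saved in order to reach an inequality of the shape \eqref{eq:KM}.

We save it as follows. Take a bounded cocycle $c(x,y,z)$ on the universal cover that is almost harmonic in each variable, and consider its upper envelope $r(x,y)=\sup_z c(x,y,z)$. The Laplacian of this bounded function dominates the \emph{sum} of the singular values of a mixed Hessian, whose antisymmetric part along the diagonal represents the class of $c$ up to a constant factor. Under the heat flow this domination deteriorates only at the rate given by the Ricci curvature, and integrating in time gives the result.

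We do not know whether $C_d=4/(d+1)$. Thus Corollary~\ref{cor:intro}(2) is weaker than \eqref{eq:KM} by the factor $1+1/d$ in the cases where \eqref{eq:KM} is known, and we obtain no characterization of ball quotients by an equality, see Question~\ref{q:sharp}. Theorem~\ref{thm:intro} says that this factor is the most that can be lost in passing from linear representations to arbitrary bounded classes.

\subsection*{Outline of the paper}
Section~\ref{sec:back} collects what we need about klt spaces, bounded cohomology and heat semigroups. There we show that the heat flow commutes with the differential on the universal cover of the regular locus of a canonical model, even when the K\"ahler-Einstein metric is incomplete.

In Section~\ref{sec:main} we first prove the estimate for the mass, Theorem~\ref{thm:mass}. We then deduce the Milnor-Wood inequality and its consequences, and finally discuss the optimality of the constants.

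\section{Foundational material}\label{sec:back}

Manifolds are connected and have no boundary, but they need not be complete. We use the conventions $\Delta=-d^*d$ on functions and $dd^c=\frac{i}{2\pi}\partial\bar\partial$. A \emph{sequence of cut-off functions} is a sequence of compactly supported smooth functions with values in $[0,1]$ which on every compact set are eventually equal to $1$.

\subsection{Klt spaces}\label{sec:klt}
Our terminology for singularities is that of \cite{KM98}.

\begin{reminder}\label{reminder}
Let $X$ be projective and klt with $K_X$ big and nef. By \cite[Thm.~3.3]{KM98} there is a birational morphism $q\colon X\to X_\can$ onto a klt variety with ample canonical divisor, and $K_X=q^*K_{X_\can}$. Since $X_\can$ is normal, $q$ is an isomorphism over an open set $U\subseteq X_{\can,\reg}$ whose complement in $X_\can$ has codimension at least two. As in \cite{CG23}, this yields a homomorphism
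\begin{equation}\label{eq:pi1}
\pi_1(X_{\can,\reg})\cong\pi_1(U)\cong\pi_1(q^{-1}(U))\longrightarrow\pi_1(X_\reg).
\end{equation}
The general complete intersection curves $C$ of the introduction lie in $q^{-1}(U)$ and form a connected family, so they are homologous there. Specializing members of $|kmK_X|$ to sums of $k$ general members of $|mK_X|$ shows that $m^{1-d}[C]$ does not depend on $m$.
\end{reminder}

For the rest of this subsection we assume that $K_X$ is ample. We embed $X$ by a very ample multiple $mK_X$, and denote by $\theta\in c_1(K_X)$ the restriction of the Fubini-Study form divided by $m$.

\begin{theorem}[{\cite[Sect.~7]{EGZ09}, \cite[Thm.~1.1]{CCH25}}]\label{thm:KE}
There is a bounded $\theta$-plurisubharmonic function $\phi$ on $X$, smooth on $X_\reg$, such that $\omega=\theta+dd^c\phi$ is the K\"ahler form of a metric $g$ on $X_\reg$ with $\Ric=-2\pi g$ and $\int_{X_\reg}\omega^d=K_X^d$. Moreover, $\theta\leq C\omega$ for some constant $C$.
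\end{theorem}

All norms and integrals on $X_\reg$ refer to this metric. The next lemma expresses analytically that the singular locus has codimension at least two.

\begin{lemma}\label{lem:cutoff}
There is a sequence of cut-off functions $\chi_k$ on $X_\reg$ such that
\[\int|d\chi_k|^2\longrightarrow0\qquad\text{and}\qquad\int|\Delta\chi_k|\log(1+|\Delta\chi_k|)\longrightarrow0.\]
\end{lemma}

\begin{proof}
If $X$ is smooth, take $\chi_k=1$. Otherwise we may assume that $m$ was chosen so large that the ideal sheaf $\mathcal I$ of the singular locus is generated by sections $s_i$ of $mK_X$. Using the Fubini-Study norm, put $\psi=\frac1m\log\sum_i|s_i|^2$. Then $\theta_\infty:=\theta+dd^c\psi$ is semipositive on $X_\reg$. Fix a smooth convex function $\ell$ with $\ell(t)=0$ for $t\leq-1$ and $\ell(t)=t$ for $t\geq1$, and set
\[\theta_k=\theta+dd^c\ell(\psi+k),\qquad\chi_k=\frac{\ell(\psi+2k)-\ell(\psi+k)}k.\]
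The form $\theta_k=(1-\ell')\theta+\ell'\theta_\infty+\ell''\,d\psi\wedge d^c\psi$ is smooth on $X$ and semipositive. The function $\chi_k$ takes values in $[0,1]$, vanishes on $\{\psi\leq-2k-1\}$ and equals $1$ outside $W_k:=\{\psi<1-k\}$.

We claim that
\begin{equation}\label{eq:masses}
\int_{X_\reg}\theta_k\wedge\omega^{d-1}=K_X^d=\int_{X_\reg}\theta_\infty\wedge\omega^{d-1}.
\end{equation}
Let $\nu\colon Y\to X$ be a resolution that is an isomorphism over $X_\reg$ and satisfies $\mathcal I\cdot\mathcal O_Y=\mathcal O_Y(-F)$ for a divisor $F$. The forms $\theta_k$ and $\theta_\infty$ extend to smooth closed forms on $Y$, in the classes $\nu^*K_X$ and $\nu^*K_X-F/m$. As $\phi$ is bounded, their Bedford-Taylor products with $(\nu^*\omega)^{d-1}$ put no mass on $F$ and compute the corresponding intersection numbers. The divisor $F$ is exceptional, so $F\cdot(\nu^*K_X)^{d-1}=0$, and \eqref{eq:masses} follows.

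Outside $W_k$ we have $\theta_k=\theta_{2k}=\theta_\infty$. By \eqref{eq:masses}, the products of these three forms with $\omega^{d-1}$ therefore have the same integral over $W_k\cap X_\reg$, and for $\theta_\infty$ this integral tends to zero. Since $k\,dd^c\chi_k=\theta_{2k}-\theta_k$, we obtain
\[\int|\Delta\chi_k|=o(1/k).\]
On the support of $\chi_k$ we have $\sum_i|s_i|^2\geq e^{-m(2k+1)}$, so $\pm dd^c\chi_k\leq e^{C'k}\theta$ for some constant $C'$. Together with $\theta\leq C\omega$ this gives $\sup\log(1+|\Delta\chi_k|)=O(k)$, which proves the second assertion. The first follows from $\int|d\chi_k|^2=-\int\chi_k\Delta\chi_k$.
\end{proof}

\begin{lemma}\label{lem:degree}
Every bounded smooth closed $2$-form $\sigma$ on $X_\reg$ satisfies
\[[\sigma]\cdot K_X^{d-1}=\int_{X_\reg}\sigma\wedge\omega^{d-1}.\]
\end{lemma}

\begin{proof}
Almost every linear section of $X$ of codimension $d-1$ is a smooth compact curve in $X_\reg$ of class $m^{d-1}K_X^{d-1}$. Crofton's formula thus gives $[\sigma]\cdot K_X^{d-1}=\int\sigma\wedge\theta^{d-1}$. The integrals involved converge absolutely, because on any curve $|\sigma|$ is at most a fixed multiple of $\omega$, and $\int\omega\wedge\theta^{d-1}<\infty$.

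Since $\theta\leq C\omega$, the function $\Delta\phi$ and the closed form $\Theta=\sum_{i=0}^{d-2}\omega^i\wedge\theta^{d-2-i}$ are bounded. Integration by parts gives
\[\int\chi_k^2|d\phi|^2\leq2\int|\phi\Delta\phi|+4\int\phi^2|d\chi_k|^2,\]
so $d\phi\in L^2$. Hence
\[\int\chi_k\,\sigma\wedge(\omega^{d-1}-\theta^{d-1})=\int\chi_k\,dd^c\phi\wedge\sigma\wedge\Theta=-\int d\chi_k\wedge d^c\phi\wedge\sigma\wedge\Theta\]
tends to zero by the Cauchy-Schwarz inequality.
\end{proof}

\subsection{Bounded cohomology and differential forms}\label{sec:bounded}
A general reference for this subsection is \cite{Fri17}. The bounded cohomology $H_b^\bullet(\Gamma,\bR)$ of a group $\Gamma$ is the cohomology of the $\Gamma$-invariants of the homogeneous complex $\ell^\infty(\Gamma^{\bullet+1})$. The norm of a class is the infimum of the sup norms of its representatives, and it suffices to consider alternating ones.

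Let $M$ be a manifold with fundamental group $\Gamma$ and universal cover $N$. We say that a closed form on $M$ \emph{represents} a bounded class if it represents its image under the natural map $H_b^\bullet(\Gamma,\bR)\to H^\bullet(M,\bR)$. For a smooth function $h$ on $N\times N$ we denote by $d_xd_yh$ its mixed Hessian, which is a bilinear form on $T_xN\times T_yN$.

A Borel fundamental domain defines an equivariant map $N\to\Gamma$, through which we regard cochains on $\Gamma$ as measurable functions on powers of $N$. Let $A$ be a $\Gamma$-equivariant operator on $L^\infty(N)$ given by a non-negative integral kernel, with $A1=1$. We write $A^{\otimes k}$ for its action in each of $k$ variables, and we assume that $A^{\otimes k}$ takes values in $C^\infty(N^k)$ for all $k$.

\begin{lemma}\label{lem:represent}
Let $c_0$ be a bounded alternating cocycle in the class $\kappa\in H^2_b(\Gamma,\bR)$. Then $c=A^{\otimes3}c_0$ is a $\Gamma$-invariant alternating cocycle on $N^3$ with $\sup|c|\leq\sup|c_0|$. The restriction of $2\,d_xd_yc(x,y,z)$ to the diagonal descends to a closed $2$-form on $M$ that represents $\kappa$.
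\end{lemma}

\begin{proof}
As $A1=1$, the operators $A^{\otimes(k+1)}$ form an equivariant chain map from $\ell^\infty(\Gamma^{\bullet+1})$ to $C^\infty(N^{\bullet+1})$. It commutes with permutations of the variables and does not increase sup norms. Differentiation along the diagonal, given on products by
\[\varphi_0\otimes\dots\otimes\varphi_k\longmapsto\varphi_0\,d\varphi_1\wedge\dots\wedge d\varphi_k,\]
is an equivariant chain map $C^\infty(N^{\bullet+1})\to\Omega^\bullet(N)$. It sends an alternating function $c$ of three variables to the form in the statement. The complex $\ell^\infty(\Gamma^{\bullet+1})$ is a resolution of $\bR$, and the $\bR[\Gamma]$-modules $\Omega^k(N)$ are injective because the action on $N$ is free and proper. Therefore all equivariant chain maps between them that extend the identity of $\bR$ are equivariantly homotopic. In particular our composition induces the natural map in cohomology.
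\end{proof}

The \emph{trace norm} $|B|_1$ of a bilinear form on a pair of Euclidean spaces is the sum of its singular values. Equivalently, it is the maximum of $\langle B,O\rangle$ over all $O$ of operator norm at most one. It satisfies
\begin{equation}\label{eq:ideal}
|a\otimes b|_1=|a||b|,\qquad|SBS'|_1\leq|S|_\op\,|B|_1\,|S'|_\op.
\end{equation}
The mass of a $2$-form is half of its trace norm.

\begin{lemma}\label{lem:linalg}
Let $E$ be a bilinear form on a Euclidean space and let $\vartheta\in\bR$. Then
\[|E|_1\geq-\cos\vartheta\cdot\tr E+\sin\vartheta\cdot\mass(E-E^T).\]
\end{lemma}

\begin{proof}
The normal form of $E-E^T$ provides an antisymmetric $J_0$ with $|J_0|_\op\leq1$ and $\langle E,J_0\rangle=\mass(E-E^T)$. The matrix $O=-\cos\vartheta\,I+\sin\vartheta\,J_0$ satisfies $O^TO=\cos^2\vartheta\,I+\sin^2\vartheta\,J_0^TJ_0\leq I$, and the right hand side is $\langle E,O\rangle$.
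\end{proof}

\subsection{Heat semigroups}\label{sec:heat}
Let $(M,g)$ be a Riemannian manifold with $\Ric\geq-\lambda g$, where $\lambda>0$, and let $N$ be its universal cover. On $N$ consider the Friedrichs extensions of $-\Delta$ and of the Hodge Laplacian $\square=\nabla^*\nabla+\Ric$ on $1$-forms. The semigroups $P_t=e^{t\Delta}$ and $Q_t=e^{-t\square}$ have smooth symmetric kernels $p_t$ and $q_t$, and
\begin{equation}\label{eq:domination}
|q_t(x,y)|_\op\leq e^{\lambda t}\,p_t(x,y).
\end{equation}
This is the domination theorem of \cite{HSU77}. It does not require completeness, see \cite[Ch.~II and VII]{Gun17}. Through their kernels, both semigroups act on bounded measurable data. We will use the following consequence of interior parabolic estimates: if functions on $N^k$ converge boundedly almost everywhere, then their images under $P_t^{\otimes k}$ converge in $C^\infty_{\mathrm{loc}}((0,\infty)\times N^k)$.

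\begin{definition}\label{def:admissible}
We call $M$ \emph{admissible} if it has finite volume and
\begin{enumerate}
\item there is a sequence of cut-off functions $\chi_k$ on $M$ with $\int_M|d\chi_k|^2\to0$;
\item $dP_t\varphi=Q_td\varphi$ for all $\varphi\in C_c^\infty(N)$ and $t>0$.
\end{enumerate}
\end{definition}

Closed manifolds are admissible, since (2) holds whenever $N$ is complete. We also note the following fact, valid for any $M$ and obtained by pulling back an auxiliary complete metric from $M$.
\begin{itemize}
\item[$(*)$] There is a sequence of cut-off functions $\eta_j$ on $N$ such that $|d\eta_j|\to0$ uniformly on the preimage of each compact subset of $M$.
\end{itemize}

\begin{lemma}\label{lem:heat}
Let $M$ be admissible and $t>0$.
\begin{enumerate}
\item We have $P_t1=1$.
\item If $\varphi\in C^\infty(N)$ and $\varphi$, $d\varphi$, $\Delta\varphi$ are bounded, then $dP_t\varphi=Q_td\varphi$ and $\Delta P_t\varphi=P_t\Delta\varphi$.
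\item There is a constant $B_t$, non-increasing in $t$, such that all bounded measurable functions $\varphi$ on $N$ and $h$ on $N\times N$ satisfy
\[|dP_t\varphi|\leq B_t\sup|\varphi|,\qquad|d_xd_yP_t^{\otimes2}h|_\op\leq B_t^2\sup|h|.\]
\end{enumerate}
\end{lemma}

\begin{proof}
The first condition in Definition~\ref{def:admissible} says that $M$ is parabolic, so $M$ is stochastically complete, see \cite{Gri99}. The heat kernel of $M$ is the sum of $p_t$ over the deck group. This gives (1).

For (2), use $(*)$ to find cut-off functions $\zeta_k=\chi_k\eta_{j(k)}$ on $N$ with $|d\zeta_k|\leq|d\chi_k|+1/k$. The integral of $P_t|d\chi_k|$ over a fundamental domain equals $\int_M|d\chi_k|$, which tends to zero. Hence $P_t|d\zeta_k|\to0$ in $L^1_{\mathrm{loc}}$. By \eqref{eq:domination} we can pass to the limit in
\[dP_t(\zeta_k\varphi)=Q_t(\zeta_kd\varphi)+Q_t(\varphi\,d\zeta_k),\]
which gives the first identity. For $u\in C_c^\infty(N)$ we have $\int|P_tu||d\zeta_k|\leq\int|u|P_t|d\zeta_k|\to0$, and $dP_tu=Q_tdu$ is integrable. The second identity then follows from
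\[\int u\,P_t\Delta\varphi=\lim_k\int\zeta_k\,P_tu\,\Delta\varphi=-\int\langle Q_tdu,d\varphi\rangle=-\int\langle du,dP_t\varphi\rangle.\]

Part (3) is the usual reverse Poincar\'e inequality, cf.~\cite[Sect.~4.7]{BGL14}. For $\varphi\in C_c^\infty(N)$, the non-negative function $w_t=P_t(\varphi^2)-(P_t\varphi)^2$ solves $(\partial_t-\Delta)w_t=2|dP_t\varphi|^2$. By the maximum principle on an exhaustion of $N$, it dominates the Duhamel solution. Using $dP_t\varphi=Q_sdP_{t-s}\varphi$ and \eqref{eq:domination}, we get
\[\sup|\varphi|^2\geq w_t\geq2\int_0^tP_s|dP_{t-s}\varphi|^2\,ds\geq2|dP_t\varphi|^2\int_0^te^{-2\lambda s}\,ds.\]
Put $B_t=(2\int_0^te^{-2\lambda s}ds)^{-1/2}$. By duality, $\int_N|\partial_vp_t(x,y)|\,dy\leq B_t|v|$ for $v\in T_xN$. This gives both estimates for compactly supported functions, and the general case follows by approximation.
\end{proof}

It remains to treat singular varieties. The Bochner technique for singular K\"ahler-Einstein metrics has been developed in the framework of RCD spaces, see \cite{Sze24} and \cite{GSS26}, and the next result belongs to that circle of ideas. We need it on a possibly infinite cover of the regular locus, and we give a direct proof.

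\begin{prop}\label{prop:admissible}
Let $X$ be a projective klt variety of dimension $d\geq2$ with ample canonical divisor. Then $M=X_\reg$, with the metric of Theorem~\ref{thm:KE}, is admissible.
\end{prop}

\begin{proof}
In view of Lemma~\ref{lem:cutoff}, we only have to check condition (2) of Definition~\ref{def:admissible}. Fix $\varphi\in C_c^\infty(N)$ and $\mu>0$. We split the Hessian of a function $u$ orthogonally as $H^++H^-$, where $H^\pm(J\cdot,J\cdot)=\pm H^\pm$ and $J$ is the complex structure.

\emph{Step 1. The equation $(\mu-\Delta)u=\varphi$ has a smooth solution on $N$ such that $u$, $du$ and $H^+$ are in $L^2$.}
Being quasi-projective, $M$ carries a complete K\"ahler form $\omega'$. For $0<\ep\leq1$ let $u_\ep=(\mu-\Delta_\ep)^{-1}\varphi$, computed for the complete metric $\omega_\ep=\omega+\ep\omega'$ on $N$. By the spectral theorem, the $L^2(\omega_\ep)$-norms of $u_\ep$, $du_\ep$ and $\Delta_\ep u_\ep$ are bounded independently of $\ep$. The exact form $dd^cu_\ep\wedge dd^cu_\ep\wedge\omega_\ep^{d-2}$ is a constant multiple of
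\[\bigl((\Delta_\ep u_\ep)^2-2|H_\ep^+|^2\bigr)\,\omega_\ep^d.\]
Multiply it by the square of a cut-off function with small gradient, which exists by completeness, and apply Stokes' theorem and the Cauchy-Schwarz inequality. In the limit this gives $\|H_\ep^+\|_{L^2(\omega_\ep)}\leq\|\Delta_\ep u_\ep\|_{L^2(\omega_\ep)}$. By interior elliptic estimates, $u_\ep$ converges in $C^\infty_{\mathrm{loc}}$ along a sequence $\ep\to0$. By Fatou's lemma the limit $u$ has the required properties.

\emph{Step 2. The part $H^-$ is in $L^2$ as well.}
We regard $u$ as a section of the flat Hilbert bundle over $M$ with fiber $\ell^2(\pi_1(M))$, so that squares of pointwise norms now include a sum over the fiber of $N\to M$. This section is smooth, as one sees by summing the interior Sobolev estimates over the lifts of a small ball. Consider the functions
\[s=|du|^2,\qquad a=|H^-|,\qquad b=|H^+|\]
on $M$. Bochner's formula reads $\frac12\Delta s=a^2+b^2+w$, where $w=(\mu-2\pi)s-\langle du,d\varphi\rangle$ is integrable. For a unit vector $v$ we have $|H^\pm(v,\cdot)|=|H^\pm(Jv,\cdot)|$, and hence $|H^\pm(v,\cdot)|^2\leq\frac12|H^\pm|^2$. It follows that
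\[|ds|^2\leq2s(a+b)^2.\]
For $R>0$ put $\bar s=s/R$ and $F=R\log(1+\bar s)$. Then
\begin{align*}
\Delta F&\geq\frac{2(a^2+b^2)}{1+\bar s}-\frac{2\bar s(a+b)^2}{(1+\bar s)^2}-2|w|
=\frac{2(a^2+b^2-2\bar sab)}{(1+\bar s)^2}-2|w|\\
&\geq\frac{a^2}{(1+\bar s)^2}-4b^2-2|w|,
\end{align*}
where we used $4\bar sab\leq a^2+4\bar s^2b^2$. Young's inequality $\alpha\beta\leq e^\alpha+\beta\log(1+\beta)$, valid for $\alpha,\beta\geq0$, gives
\[\frac1R\Bigl|\int\chi_k\Delta F\Bigr|=\frac1R\Bigl|\int F\Delta\chi_k\Bigr|\leq\int_{\supp\Delta\chi_k}(1+\bar s)+\int|\Delta\chi_k|\log(1+|\Delta\chi_k|).\]
For the functions $\chi_k$ of Lemma~\ref{lem:cutoff} the right hand side tends to zero, since $1+\bar s$ is integrable. Thus $\int a^2(1+\bar s)^{-2}\leq\int(4b^2+2|w|)$, and letting $R\to\infty$ shows that $a\in L^2$.

\emph{Step 3. Conclusion.}
Let $\xi$ be either $u$ or $du$, still viewed on $M$. By the first two steps, $\xi$ and $\nabla\xi$ are in $L^2$. The bounded sections $\xi_R=\xi/\sqrt{1+|\xi|^2/R}$ converge to $\xi$ in $W^{1,2}$ as $R\to\infty$. For fixed $R$ we have $\chi_k\xi_R\to\xi_R$ in $W^{1,2}$, because $\int|d\chi_k|^2\to0$. Going back to $N$ and multiplying by the functions $\eta_j$ of $(*)$, we see that $\xi$ is a $W^{1,2}$-limit of smooth functions, respectively forms, with compact support in $N$.

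So $u$ and $du$ lie in the form domains of the two Friedrichs extensions. They satisfy $(\mu-\Delta)u=\varphi$ and $(\mu+\square)du=d\varphi$, and therefore
\[d(\mu-\Delta)^{-1}\varphi=(\mu+\square)^{-1}d\varphi\qquad\text{for all }\mu>0.\]
Pairing with a test form and using the injectivity of the Laplace transform gives $dP_t\varphi=Q_td\varphi$.
\end{proof}

\section{The main result}\label{sec:main}

We now prove the results stated in the introduction. The complex structure plays no role in the first subsection.

\subsection{The estimate for the mass}
We write $\av$ for the mean value over a manifold of finite volume.

\begin{theorem}\label{thm:mass}
Let $(M,g)$ be an admissible manifold with $\Ric\geq-\lambda g$, where $\lambda>0$, and let $\kappa\in H^2_b(\pi_1(M),\bR)$. Then
\[\inf_\sigma\ \av\mass(\sigma)\leq\frac{2\lambda}\pi\|\kappa\|\qquad\text{and}\qquad\inf_\sigma\ \sup_M\mass(\sigma)\leq\lambda\|\kappa\|,\]
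where $\sigma$ runs over the bounded smooth closed $2$-forms representing $\kappa$.
\end{theorem}

We first set up the proof. Put $\Gamma=\pi_1(M)$, fix $L>\|\kappa\|$, and choose an alternating cocycle $c_0$ in the class $\kappa$ with $|c_0|\leq L$. For $T>0$ let
\[A_T=\frac1T\int_T^{2T}P_s\,ds,\qquad c=A_T^{\otimes3}c_0,\qquad\delta=\frac{2L}T.\]
The operator $A_T$ factors through $P_T$, so Lemma~\ref{lem:represent} applies to it, and $|c|\leq L$. Since $\Delta A_T=(P_{2T}-P_T)/T$, the Laplacian of $c$ in any one of its variables is at most $\delta$ in absolute value. The differential of $c$ is bounded by Lemma~\ref{lem:heat}(3).

Choose a point $o\in N$ and define
\[f(x,y)=c(x,y,o),\qquad r(x,y)=\sup_{z\in N}c(x,y,z).\]
The function $f$ is bounded and antisymmetric, but in general not $\Gamma$-invariant. The cocycle identity reads
\begin{equation}\label{eq:cocycle}
c(x,y,z)=f(x,y)+f(y,z)-f(x,z).
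\end{equation}
The function $r$ is measurable and $\Gamma$-invariant, and $0\leq r\leq L$ because $c(x,y,x)=0$. We let both functions evolve under $\bP_t:=P_t^{\otimes2}$ and write $f_t=\bP_tf$ and $r_t=\bP_tr$.

The following estimate is the heart of the argument. Comparing a mixed Hessian with the Laplacians in the two variables is familiar from the doubling of variables \cite{IL90} and from couplings of Brownian motions \cite{Cra91}.

\begin{prop}\label{prop:key}
For every $t>0$, the following inequality holds on $N\times N$:
\[2e^{-2\lambda t}\,\bigl|d_xd_y(r_t-f_t)\bigr|_1\leq(\Delta_x+\Delta_y)(r_t-f_t)+2\delta.\]
\end{prop}

\begin{proof}
Let $z_1,z_2,\dots$ be a dense sequence in $N$ and put $\varphi_j=f(\cdot,z_j)$. These functions are bounded, have bounded differentials, and satisfy $|\Delta\varphi_j|\leq\delta$. By \eqref{eq:cocycle},
\[r(x,y)-f(x,y)=\sup_j\bigl(\varphi_j(y)-\varphi_j(x)\bigr).\]
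This is the bounded pointwise limit of the smooth functions
\[h_n(x,y)=\frac1n\log\sum_{j=1}^ne^{n(\varphi_j(y)-\varphi_j(x))}.\]
So it suffices to prove the inequality with $\bP_th_n$ in place of $r_t-f_t$. Fix $n$ and write $h=h_n$.

At a point $(x,y)$, let $w_1,\dots,w_n$ be the probability weights proportional to the terms of the sum, and put
\[a_j=d\varphi_j(x)-\sum_iw_i\,d\varphi_i(x),\qquad b_j=d\varphi_j(y)-\sum_iw_i\,d\varphi_i(y).\]
Differentiation gives
\begin{align*}
\Delta_xh&=n\sum_jw_j|a_j|^2-\sum_jw_j\Delta\varphi_j(x),\\
\Delta_yh&=n\sum_jw_j|b_j|^2+\sum_jw_j\Delta\varphi_j(y),\\
d_xd_yh&=-n\sum_jw_j\,a_j\otimes b_j.
\end{align*}
Since $2|a_j\otimes b_j|_1\leq|a_j|^2+|b_j|^2$, we obtain
\begin{equation}\label{eq:timezero}
2|d_xd_yh|_1\leq(\Delta_x+\Delta_y)h+2\delta.
\end{equation}

Next we claim that
\begin{equation}\label{eq:commute}
d_xd_y\bP_th=(Q_t\otimes Q_t)\,d_xd_yh,\qquad(\Delta_x+\Delta_y)\bP_th=\bP_t(\Delta_x+\Delta_y)h.
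\end{equation}
By Lemma~\ref{lem:heat}(2), these identities hold for any polynomial in the functions $\varphi_j(x)$ and $\varphi_j(y)$. Now $h$ is a smooth function of $2n$ of these functions, which take values in $[-L,L]$. Approximate this smooth function in $C^2([-L,L]^{2n})$ by polynomials. Then $h$, $d_xd_yh$, $\Delta_xh$ and $\Delta_yh$ are approximated uniformly on $N\times N$, and \eqref{eq:commute} follows.

By \eqref{eq:commute}, \eqref{eq:ideal} and \eqref{eq:domination}, we have
\[|d_xd_y\bP_th|_1\leq e^{2\lambda t}\,\bP_t|d_xd_yh|_1.\]
Applying $\bP_t$ to \eqref{eq:timezero} now finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mass}]
We restrict Proposition~\ref{prop:key} to the diagonal. For $t>0$ define
\[u_t(x)=r_t(x,x),\qquad\beta_t=(d_yr_t)|_{y=x},\qquad E_t=d_xd_y(r_t-f_t)|_{y=x}.\]
Applying $P_t^{\otimes3}$ to \eqref{eq:cocycle} shows that $d_xd_yf_t=d_xd_y\,(P_tA_T)^{\otimes3}c_0$. By Lemma~\ref{lem:represent}, the restriction of $2\,d_xd_yf_t$ to the diagonal is thus a $\Gamma$-invariant $2$-form representing $\kappa$. In particular $u_t$, $\beta_t$ and $E_t$ all descend to $M$, and
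\begin{equation}\label{eq:sigma}
\sigma_t:=E_t^T-E_t=2\,d_xd_yf_t|_{y=x}-d\beta_t
\end{equation}
is a closed form representing $\kappa$. We have $0\leq u_t\leq L$. By Lemma~\ref{lem:heat}(3), the tensors $du_t$, $E_t$ and $\sigma_t$ are bounded, uniformly for $t$ bounded away from zero.

The function $(\Delta_x+\Delta_y)f_t$ is antisymmetric, so it vanishes on the diagonal, while $(\Delta_x+\Delta_y)r_t=\partial_tr_t$. Proposition~\ref{prop:key} therefore gives
\begin{equation}\label{eq:diag}
\partial_tu_t+2\delta\geq2e^{-2\lambda t}|E_t|_1.
\end{equation}
Since a $2$-form has trace zero, the chain rule gives
\begin{equation}\label{eq:chain}
\Delta u_t=\partial_tu_t+2\tr E_t.
\end{equation}
We integrate \eqref{eq:chain} against the cut-off functions $\chi_k$. The left hand side contributes $-\int\langle d\chi_k,du_t\rangle$, which tends to zero. The function $\tr E_t$ is bounded, and $\partial_tu_t$ is bounded from below by \eqref{eq:diag}. So $\partial_tu_t$ is integrable by Fatou's lemma, and dominated convergence gives
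\begin{equation}\label{eq:V}
V(t):=\av\partial_tu_t=-2\av\tr E_t.
\end{equation}
By Tonelli's theorem, for $0<t_0<t_1$ we have
\begin{equation}\label{eq:total}
\int_{t_0}^{t_1}V(t)\,dt=\av(u_{t_1}-u_{t_0})\leq L.
\end{equation}

Let $\mathfrak m$ be the first infimum in the statement of the theorem, so that $\av\mass(\sigma_t)\geq\mathfrak m$ for all $t$. Define an angle $\vartheta=\vartheta(t)\in(0,\pi/2)$ by
\[\cos\vartheta=e^{-2\lambda t}.\]
Apply Lemma~\ref{lem:linalg} with this angle to the right hand side of \eqref{eq:diag} and take mean values. By \eqref{eq:sigma} and \eqref{eq:V} we get
\[V+2\delta\geq V\cos^2\vartheta+2\mathfrak m\sin\vartheta\cos\vartheta,\]
that is,
\[V\geq2\mathfrak m\cot\vartheta-\frac{2\delta}{\sin^2\vartheta}.\]
Now $\cot\vartheta\,dt=d\vartheta/(2\lambda)$, so \eqref{eq:total} yields
\[L\geq\frac{\mathfrak m}\lambda\bigl(\vartheta(t_1)-\vartheta(t_0)\bigr)-2\delta\int_{t_0}^{t_1}\frac{dt}{\sin^2\vartheta}.\]
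In this inequality only $\delta$ depends on $T$. We let first $T\to\infty$, then $t_0\to0$ and $t_1\to\infty$, and obtain $L\geq\pi\mathfrak m/(2\lambda)$. As $L>\|\kappa\|$ was arbitrary, the first assertion follows.

For the second one, let $\sigma$ be the average of the forms $\sigma_t$ over $[t_0,t_1]$ with respect to the weight $e^{-2\lambda t}$. It is bounded and represents $\kappa$. We have $\mass(\sigma_t)\leq|E_t|_1$ by Lemma~\ref{lem:linalg}. Integrating \eqref{eq:diag} in time at a fixed point of $M$ therefore gives
\[\frac{e^{-2\lambda t_0}-e^{-2\lambda t_1}}\lambda\,\mass(\sigma)\leq L+2\delta(t_1-t_0),\]
and we conclude by taking the same limits as before.
\end{proof}

Since closed manifolds are admissible, this proves the inequality in Theorem~\ref{thm:riem}.

\subsection{The inequality}
On a K\"ahler manifold $(M,\omega)$ of dimension $d$, a real $2$-form $\sigma$ satisfies $\sigma\wedge\omega^{d-1}=\frac1d\langle\sigma,\omega\rangle\,\omega^d$. As $\omega$ has comass one, it follows that
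\begin{equation}\label{eq:wirtinger}
|\sigma\wedge\omega^{d-1}|\leq\frac{\mass(\sigma)}d\,\omega^d.
\end{equation}

\begin{proof}[Proof of the inequality in Theorem~\ref{thm:intro}]
Pull $\kappa$ back along \eqref{eq:pi1}. This does not increase its norm. By Reminder~\ref{reminder}, passing from $X$ to $X_\can$ changes neither $\kappa\cdot K_X^{d-1}$ nor $K_X^d$. So we may assume that $K_X$ is ample.

Equip $X_\reg$ with the metric of Theorem~\ref{thm:KE}. By Lemma~\ref{lem:degree} and \eqref{eq:wirtinger}, every bounded closed form $\sigma$ representing $\kappa$ satisfies
\[|\kappa\cdot K_X^{d-1}|=\Bigl|\int_{X_\reg}\sigma\wedge\omega^{d-1}\Bigr|\leq\av\mass(\sigma)\cdot\frac{K_X^d}d.\]
By Proposition~\ref{prop:admissible}, we can apply Theorem~\ref{thm:mass} with $\lambda=2\pi$. It shows that the infimum of $\av\mass(\sigma)$ is at most $4\|\kappa\|$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:intro}]
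The real Euler class of an action on the circle is represented, up to sign, by half of the orientation cocycle, see \cite{Ghy87} and \cite{Fri17}. So it comes from a bounded class of norm at most $1/2$, which gives (1).

The bounded K\"ahler class of $G$ is defined by integrating the K\"ahler form over geodesic triangles, and it has norm $\pi\rk(G)$ by \cite{DT87} and \cite{CO03}. Thus $\tau(\rho)=\kappa\cdot K_X^{d-1}$ with $\|\kappa\|\leq\rk(G)/4$, which gives (2).

The bounded cohomology of $X_\reg$ is isometrically isomorphic to that of its fundamental group, and the $\ell^1$-seminorm of a homology class is the supremum of its values on bounded classes of norm at most one \cite{Gro82}. Theorem~\ref{thm:intro} therefore says that $\|K_X^{d-1}\|_1\leq4K_X^d/d$. By \cite{BG88}, the $\ell^1$-seminorm of an integral class $a$ of degree two is the infimum of $2|\chi(\Sigma)|/k$, taken over all $k\geq1$ and all maps from closed oriented surfaces $\Sigma$ without spherical components that represent $ka$. Taking $a=[C]$ gives (3).
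\end{proof}

\begin{rem}[Non-minimal varieties]
Suppose that $X$ is projective and klt, and that $K_X$ is only big. The canonical model exists by \cite{BCHM10}, and the inverse of $X\dashrightarrow X_\can$ is an open embedding on a smooth open set $U$ whose complement has codimension at least two. So \eqref{eq:pi1} is still defined. Theorem~\ref{thm:intro} then holds with $K_X^d$ replaced by $\vol(K_X)$, and with the curve class defined by complete intersections in $U$.
\end{rem}

For smooth varieties, neither projectivity nor bigness is needed, and we can also bound the powers of $\kappa$.

\begin{cor}\label{cor:kahler}
Let $X$ be a compact K\"ahler manifold of dimension $d$, and let $\alpha$ be a nef $(1,1)$-class such that $\alpha-c_1(K_X)$ is nef. Then every $\kappa\in H^2_b(\pi_1(X),\bR)$ satisfies
\[|\kappa\cdot\alpha^{d-1}|\leq\frac{4\|\kappa\|}d\,\alpha^d\qquad\text{and}\qquad|\kappa^k\cdot\alpha^{d-k}|\leq\Bigl(\frac{2\pi\|\kappa\|}d\Bigr)^k\alpha^d\quad\text{for }1\leq k\leq d.\]
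\end{cor}

\begin{proof}
By continuity we may assume that $\alpha$ and $\alpha-c_1(K_X)$ are K\"ahler classes. Let $\gamma$ be a K\"ahler form in the latter. By the theorem of Aubin and Yau \cite{Aub78,Yau78}, there is a K\"ahler form $\omega\in\alpha$ with Ricci form $2\pi(\gamma-\omega)$. So Theorem~\ref{thm:mass} applies with $\lambda=2\pi$, and the first inequality follows from \eqref{eq:wirtinger}.

For $\sigma=\sum_{i=1}^da_i\,e^{2i-1}\wedge e^{2i}$, the inequalities of Wirtinger and Maclaurin give
\[|\sigma^k\wedge\omega^{d-k}|\leq\binom dk^{-1}\sum_{i_1<\dots<i_k}|a_{i_1}\cdots a_{i_k}|\;\omega^d\leq\Bigl(\frac{\mass(\sigma)}d\Bigr)^k\omega^d.\]
The second inequality then follows from the pointwise bound in Theorem~\ref{thm:mass}.
\end{proof}

\subsection{The optimality of the constants}

\begin{proof}[End of the proofs of Theorems~\ref{thm:intro} and~\ref{thm:riem}]
Smooth compact ball quotients $X$ exist in every dimension $d$ by \cite{Bor63}. Let $\omega_0$ be the K\"ahler form of holomorphic sectional curvature $-1$ on $X$, so that $c_1(K_X)=\frac{d+1}{4\pi}[\omega_0]$. Integrating $\omega_0/4\pi$ over geodesic triangles defines a bounded class $\kappa$ with $\|\kappa\|\leq1/4$, by \cite{DT87}. Hence
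\[\kappa\cdot K_X^{d-1}=\frac{K_X^d}{d+1}\geq\frac4{d+1}\|\kappa\|\,K_X^d,\]
and $C_d\geq4/(d+1)$.

Suppose that Theorem~\ref{thm:riem} holds in all dimensions with a constant $C$ in place of $2/\pi$. Applying it to $X$, with the K\"ahler-Einstein metric in $c_1(K_X)$, and using \eqref{eq:wirtinger}, we get $2\pi C/d\geq4/(d+1)$. Letting $d\to\infty$ gives $C\geq2/\pi$.
\end{proof}

\begin{rem}[Non-linear actions]\label{rem:kodaira}
Over a curve, the Euler numbers of actions on the circle obey the same bound as those of representations into $\mathrm{PSL}_2(\bR)$. This fails in dimension two. Let $X$ be a smooth canonically polarized surface. For a representation into $\mathrm{PSL}_2(\bR)$ with $e\cdot K_X\neq0$, the Higgs field embeds a line bundle of degree $|e\cdot K_X|$ into $\Omega_X^1$. Semistability of $\Omega^1_X$ gives $|e\cdot K_X|\leq K_X^2/2$.

Now let $X\to B$ be a Kodaira fibration. The group $\pi_1(X)$ acts on the circle at infinity of the universal cover of a fiber, with Euler class $\pm c_1(K_{X/B})$, see \cite{Mor88}. Since $(K_X-K_{X/B})^2=0$ and $K_{X/B}^2>0$, we find
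\[|e\cdot K_X|=\tfrac12\bigl(K_X^2+K_{X/B}^2\bigr)>\tfrac12K_X^2.\]
In this example we also have $|e\cdot K_X|=K_X^2-c_2(X)$. The bound $|e\cdot K_X|\leq\frac23K_X^2$ that would follow from $C_2=4/3$ is thus exactly the Miyaoka-Yau inequality for $X$.
\end{rem}

This example and the equality case of \eqref{eq:KM} suggest the following question.

\begin{question}\label{q:sharp}
Is $C_d=4/(d+1)$? If so, is this constant attained by a class of non-zero norm only when $X_\can$ is a quasi-\'etale quotient of a smooth ball quotient?
\end{question}

\begin{thebibliography}{BCHM10}

\bibitem[Aub78]{Aub78} T.~Aubin, \emph{\'Equations du type Monge-Amp\`ere sur les vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Sci. Math. (2) \textbf{102} (1978).

\bibitem[BGL14]{BGL14} D.~Bakry, I.~Gentil and M.~Ledoux, \emph{Analysis and geometry of Markov diffusion operators}, Springer, 2014.

\bibitem[BG88]{BG88} J.~Barge and \'E.~Ghys, \emph{Surfaces et cohomologie born\'ee}, Invent. Math. \textbf{92} (1988).

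\bibitem[BCG91]{BCG91} G.~Besson, G.~Courtois and S.~Gallot, \emph{Volume et entropie minimale des espaces localement sym\'etriques}, Invent. Math. \textbf{103} (1991).

\bibitem[BCHM10]{BCHM10} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[Bor63]{Bor63} A.~Borel, \emph{Compact Clifford-Klein forms of symmetric spaces}, Topology \textbf{2} (1963).

\bibitem[BI07]{BI07} M.~Burger and A.~Iozzi, \emph{Bounded differential forms, generalized Milnor-Wood inequality and an application to deformation rigidity}, Geom. Dedicata \textbf{125} (2007).

\bibitem[CaW22]{CaW22} C.~Campagnolo and S.~Wang, \emph{An $\ell_1$-norm-mass inequality for complete manifolds}, arXiv:2203.04131.

\bibitem[CCH+25]{CCH25} Y.~Chen, S.-K.~Chiu, M.~Hallgren, G.~Sz\'ekelyhidi, T.~D.~T\^o and F.~Tong, \emph{On K\"ahler-Einstein currents}, arXiv:2502.09825.

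\bibitem[C\O03]{CO03} J.-L.~Clerc and B.~\O rsted, \emph{The Gromov norm of the Kaehler class and the Maslov index}, Asian J. Math. \textbf{7} (2003).

\bibitem[CoW18]{CoW18} C.~Connell and S.~Wang, \emph{Homological norms on nonpositively curved manifolds}, arXiv:1810.00124.

\bibitem[CG23]{CG23} M.~Costantini and D.~Greb, \emph{Milnor-Wood inequality for klt varieties of general type and uniformization}, arXiv:2308.05586.

\bibitem[CGT26]{CGT26} M.~Costantini, D.~Greb and C.~Tamborini, \emph{Arakelov inequalities and characterization of totally geodesic ball quotients in $\mathcal A_g$}, arXiv:2609.37023.

\bibitem[Cra91]{Cra91} M.~Cranston, \emph{Gradient estimates on manifolds using coupling}, J. Funct. Anal. \textbf{99} (1991).

\bibitem[DT87]{DT87} A.~Domic and D.~Toledo, \emph{The Gromov norm of the Kaehler class of symmetric domains}, Math. Ann. \textbf{276} (1987).

\bibitem[EGZ09]{EGZ09} P.~Eyssidieux, V.~Guedj and A.~Zeriahi, \emph{Singular K\"ahler-Einstein metrics}, J. Amer. Math. Soc. \textbf{22} (2009).

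\bibitem[Fri17]{Fri17} R.~Frigerio, \emph{Bounded cohomology of discrete groups}, Amer. Math. Soc., 2017.

\bibitem[Ghy87]{Ghy87} \'E.~Ghys, \emph{Groupes d'hom\'eomorphismes du cercle et cohomologie born\'ee}, Contemp. Math. \textbf{58}, Part III (1987).

\bibitem[Gri99]{Gri99} A.~Grigor'yan, \emph{Analytic and geometric background of recurrence and non-explosion of the Brownian motion on Riemannian manifolds}, Bull. Amer. Math. Soc. \textbf{36} (1999).

\bibitem[Gro82]{Gro82} M.~Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES \textbf{56} (1982).

\bibitem[G\"un17]{Gun17} B.~G\"uneysu, \emph{Covariant Schr\"odinger semigroups on Riemannian manifolds}, Birkh\"auser, 2017.

\bibitem[GSS26]{GSS26} B.~Guo, J.~Song and J.~Sturm, \emph{Ricci entropy, RCD structures and K\"ahler spaces}, arXiv:2609.28986.

\bibitem[HSU77]{HSU77} H.~Hess, R.~Schrader and D.~A.~Uhlenbrock, \emph{Domination of semigroups and generalization of Kato's inequality}, Duke Math. J. \textbf{44} (1977).

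\bibitem[IL90]{IL90} H.~Ishii and P.-L.~Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations \textbf{83} (1990).

\bibitem[KM98]{KM98} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[KM10]{KM10} V.~Koziarz and J.~Maubon, \emph{The Toledo invariant on smooth varieties of general type}, J. Reine Angew. Math. \textbf{649} (2010).

\bibitem[KM17]{KM17} V.~Koziarz and J.~Maubon, \emph{Maximal representations of uniform complex hyperbolic lattices}, Ann. of Math. (2) \textbf{185} (2017).

\bibitem[Mil58]{Mil58} J.~Milnor, \emph{On the existence of a connection with curvature zero}, Comment. Math. Helv. \textbf{32} (1958).

\bibitem[Mor88]{Mor88} S.~Morita, \emph{Characteristic classes of surface bundles and bounded cohomology}, in: A f\^ete of topology, Academic Press, 1988.

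\bibitem[Sz\'e24]{Sze24} G.~Sz\'ekelyhidi, \emph{Singular K\"ahler-Einstein metrics and RCD spaces}, arXiv:2408.10747.

\bibitem[VZ07]{VZ07} E.~Viehweg and K.~Zuo, \emph{Arakelov inequalities and the uniformization of certain rigid Shimura varieties}, J. Differential Geom. \textbf{77} (2007).

\bibitem[Woo71]{Woo71} J.~W.~Wood, \emph{Bundles with totally disconnected structure group}, Comment. Math. Helv. \textbf{46} (1971).

\bibitem[Xu26]{Xu26} W.-Y.~Xu, \emph{Sharp Arakelov type inequalities and ball uniformization}, arXiv:2612.26052.

\bibitem[Yau78]{Yau78} S.-T.~Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I}, Comm. Pure Appl. Math. \textbf{31} (1978).

\end{thebibliography}

\end{document}
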